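\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\oS}{\overline{S}}
\newcommand{\oT}{\overline{T}}
\newcommand{\oF}{\overline{F}}
\newcommand{\oX}{\overline{\mathcal{X}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Vol}{Vol}
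\DeclareMathOperator{\tp}{top}

\begin{document}
\title[Square-tiled surfaces in an orbit closure]{The number of square-tiled surfaces in an orbit closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An orbit closure of translation surfaces is {\it arithmetic} if it contains a surface tiled by squares. We prove that in every arithmetic orbit closure, the generating function for the weighted number of surfaces with a given number of squares is quasimodular. For strata, this is a theorem of Eskin and Okounkov. We follow the method of Engel and Smillie, who counted convex tilings of the sphere by integrating the Siegel theta function of a Hermitian lattice. First, we relate the number of tilings to the cycles defined by positive norm vectors in a degenerating family of Hermitian lattices. Then, we enlarge the family until its homology is carried by compact cycles along which the lattice does not degenerate. Next, we integrate the theta function over these cycles. Finally, we remove the contribution of the boundary by induction.
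\end{abstract}

\maketitle

\section{Introduction}

A {\it square-tiled surface} is built from finitely many unit squares by gluing right sides to left sides and top sides to bottom sides. These surfaces are the integer points of the strata of translation surfaces. The group $GL_2^+(\R)$ acts on each stratum, and an orbit closure is {\it arithmetic} if it contains a square-tiled surface. Our aim is to count the square-tiled surfaces in a given orbit closure.

For an entire stratum, Eskin and Okounkov \cite{eo} proved that the generating function is quasimodular, building on \cite{dijkgraaf, kz, bo}. There are analogues for spin components \cite{eop}, for quadratic differentials \cite{eo2}, and for differentials of order $3$, $4$, and $6$ \cite{engel}. All of these rest on the representation theory of symmetric groups. That theory detects the ramification of a cover of the torus, but not whether the cover lies in an orbit closure such as the gothic locus \cite{mmw}. To our knowledge, it has been open whether quasimodularity holds for a general orbit closure.

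Let $n_\cM(d)$ be the number of surfaces with $d$ squares in an orbit closure $\cM$, each weighted by the inverse of the order of its automorphism group, see Definition \ref{count}. The {\it rank} of $\cM$ is half the dimension of the image of its tangent space in absolute cohomology. We prove:

\begin{theorem}\label{intro} Let $\cM$ be an arithmetic orbit closure of dimension $\delta$ and rank $r$. There is an integer $N$ such that $$\sum_{d\geq 1} n_\cM(d)\,q^d$$ is a sum of quasimodular forms for $\Gamma_0(N)$, of even weights at most $2\delta-2r$. \end{theorem}

The same argument applies to tilings by triangles and hexagons, see Theorem \ref{general}. It also shows that the Masur-Veech volume of $\cM$ lies in $\Q\pi^{2r}$, which Koziarz and Nguyen \cite{kn} proved when $\delta=2r$. We do not determine the least level $N$.

Our model is the count of convex tilings of the sphere by Engel and Smillie \cite{es}, which uses no representation theory. There, the tilings are the orbits of positive norm vectors in a Hermitian lattice of signature $(1,s)$, and the generating function is extracted from the integral of the Siegel theta function over the moduli space. Over an orbit closure, the Hermitian lattice has higher signature and a radical, and it degenerates at the boundary. Such a family is a {\it Hermitian variation} in the sense of Definition \ref{variation}. The vectors of norm $d$ which lie in the Hodge bundle define a cohomology class $[Z_d]$ on a compactification of the base. Our second theorem supplies the modularity:

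\begin{theorem}\label{modularity} Let $T$ be a Hermitian variation of weight $w$ on the complement of a normal crossings divisor in a smooth projective variety $\oS$. Then $$\sum_{d\geq 0}\,[Z_d]\,q^d$$ is a quasimodular form of weight $w$ for some $\Gamma_0(N)$, with values in the cohomology of $\oS$. \end{theorem}

On the open part of $\oS$, and without a radical, this is a theorem of Kudla and Millson \cite{km}. Kudla \cite{kudla} asked for an extension to toroidal compactifications, see the survey \cite{survey}. The closest results we know are those of Greer and Tayou \cite{gt} on compactified ball quotients, and of Oberdieck and Pixton \cite{op} on the moduli space of stable curves.

In Section 2, we describe the Hermitian lattice attached to an orbit closure. In Section 3, we define the classes $[Z_d]$. By Proposition \ref{localize}, an intersection number with $[Z_d]$ counts the tilings in $\cM$ together with those in finitely many varieties of smaller dimension. Section 4 contains the proof of Theorem \ref{modularity}. We never integrate the theta function near a degeneration. Instead, we add a large definite lattice, and use the decomposition theorem to break each homology class into compact cycles along which the lattice is locally constant. In Section 5, we deduce Theorem \ref{intro} and the statement about volumes.

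\section{Orbit Closures and Tilings}

Fix an imaginary quadratic field $K\subset\C$, with ring of integers $\cO$ and quadratic character $\chi$. For square-tilings, $\cO=\Z[i]$. Given an $\cO$-module $\Lambda$, we write $\Lambda_\C:=\Lambda\otimes_\cO\C$.

A {\it translation surface} is a triple $(X,\omega,\Sigma)$, where $X$ is a compact Riemann surface, $\omega$ is a holomorphic one-form which is nonzero on every component, and $\Sigma$ is a finite set which contains the zeroes of $\omega$ and meets every component. For the sake of induction, we allow $X$ to be disconnected. The surfaces of a fixed topological type form an algebraic orbifold called a {\it stratum}, on which the class $[\omega]\in H^1(X,\Sigma;\C)$ is a local coordinate.

We call the surface a {\it tiling} if $[\omega]\in H^1(X,\Sigma;\cO)$. Then integrating $\omega$ gives a cover $X\to\C/\cO$ which sends $\Sigma$ to the origin. Its degree is $Q([\omega])$, where $$Q(v):=\frac{1}{{\rm Area}(\C/\cO)}\cdot\frac{i}{2}\int_X v\wedge\overline{v}.$$ When $\cO=\Z[i]$, the degree is the number of squares.

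\begin{definition} A {\it Hermitian lattice} is a finitely generated projective $\cO$-module with a possibly degenerate Hermitian form $\langle\,,\rangle$ such that $Q(v)=\langle v,v\rangle$ is an integer for all $v$. It has {\it type} $(a,b,t)$ if its radical has rank $t$ and the quotient by the radical has signature $(a,b)$. Its {\it weight} is $w:=a+b+2t$. \end{definition}

Thus the weight is the rank of the lattice plus the rank of its radical. The Hermitian lattice $H^1(X,\Sigma;\cO)=H^1(X,\Sigma;\Z)\otimes\cO$ is a mixed Hodge structure, with $\cO$ of Hodge type $(0,0)$. Its radical is the kernel $W_0$ of the map to absolute cohomology.

\begin{definition} An irreducible closed algebraic subvariety $\cM$ of a stratum is {\it Hodge-linear} if at every point, every branch of $\cM$ is an open subset of $T_\C$ for a primitive sublattice $T\subset H^1(X,\Sigma;\cO)$ which is a mixed Hodge substructure. The {\it type} and {\it weight} of $\cM$ are those of $T$. We say $\cM$ is {\it defined over $\Q$} if the subspaces $T_\C$ are. \end{definition}

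The radical of $T$ is $T\cap W_0$, because a polarization is nondegenerate on any Hodge substructure.

Eskin, Mirzakhani, and Mohammadi \cite{emm} proved that an orbit closure of connected surfaces is locally defined by real linear equations. By work of Wright \cite{wright}, the equations are rational when the orbit closure is arithmetic. Filip \cite{filip1, filip2} showed that orbit closures are algebraic, and described them by Hodge theory. We need his results in the following form.

\begin{proposition}\label{hodge} An arithmetic orbit closure of dimension $\delta$ and rank $r$ is Hodge-linear of type $(r,r,\delta-2r)$, and is defined over $\Q$. \end{proposition}

\begin{proof} Let $T_\Q\subset H^1(X,\Sigma;\Q)$ be the tangent local system, and let $V$ be its image in $H^1(X;\Q)$. By \cite{filip1}, $V$ is a variation of Hodge substructures. It is irreducible \cite{wright} with infinite monodromy, whereas $W_0$ has finite monodromy. So there is no nonzero flat map from $V$ to a quotient of $W_0$.

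Let $V'$ be the preimage of $V$ in $H^1(X,\Sigma;\Q)$, taken modulo $T_\Q\cap W_0$. Then $T_\Q$ defines a flat section $V\to V'$. By the theorem of the fixed part \cite{sz}, the flat maps $V\to V'$ form a mixed Hodge structure. Composition with the projection embeds this structure into ${\rm End}(V)$. Our section is sent to the identity, and hence has Hodge type $(0,0)$. Therefore $T_\Q$ is a mixed Hodge substructure. \end{proof}

\begin{remark} Let $k=6$, $4$, or $3$ and $\cO=\Z[\zeta_k]$. The canonical cyclic covers of the $k$-differentials of finite area in a connected component of a stratum form a Hodge-linear variety, whose lattice $T$ is an eigenlattice of the deck group. Its tilings correspond to tilings of the base surface by triangles, squares, or bicolored hexagons. The convex tilings of \cite{thurston, es} are of this kind. \end{remark}

\begin{definition}\label{count} Let $m_\cM(X)$ be the number of branches of $\cM$ through $X$ in a period chart. Define $$n_\cM(d):=\sum_X\frac{m_\cM(X)}{|\Aut(X)|}\qquad\textrm{and}\qquad h_\cM(q):=\sum_{d\geq 1}n_\cM(d)\,q^d,$$ where $X$ ranges over the tilings of degree $d$, and automorphisms are required to preserve $\omega$ and $\Sigma$. \end{definition}

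The factor $m_\cM(X)$ equals one at the smooth points of $\cM$. It can be dropped, see Remark \ref{plain}.

\section{The Hermitian Lattice at the Boundary}

Let $\oS$ be a smooth connected projective variety, and let $j:S\to\oS$ be the complement of a simple normal crossings divisor. We refer to \cite{sz, kashiwara} for admissible variations and their limits.

\begin{definition}\label{variation} A {\it Hermitian variation} of type $(a,b,t)$ and weight $w=a+b+2t$ is a local system $T$ of Hermitian lattices of this type on $S$, with unipotent local monodromy and constant radical $R$. We require that $T$ underlie an admissible variation of mixed Hodge structure, on which $\cO$ acts by endomorphisms, such that:
\begin{enumerate}
\item $R=W_0$ has Hodge type $(0,0)$, and
\item $(T/R)_\C$ is the orthogonal sum of a positive definite subspace of Hodge type $(1,0)$ and a negative definite subspace of Hodge type $(0,1)$.
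\end{enumerate}
Here $T_\C$ is viewed as a summand of $T\otimes_\Z\C$. \end{definition}

Let $\oT$ be Deligne's canonical extension of the flat bundle $T_\C$, and let $\oF\subset\oT$ be the extended Hodge bundle, which has rank $a$. Define $$\cN:=\oT/\oF,\qquad n:={\rm rank}\,\cN=b+t,\qquad \cL:=j_*T.$$ The stalk $\cL_s$ consists of the vectors which are invariant under the local monodromy at $s$. These extend to sections of $\oT$, so there is a map $\sigma:\cL\to\cN$. Let $|\cL|$ be the \'etal\'e space of $\cL$. It is a Hausdorff complex manifold, locally isomorphic to $\oS$. Define $$Z_d:=\{(s,v)\in|\cL|\,\big{|}\,Q(v)=d,\ \sigma_s(v)=0\}.$$

\begin{lemma}\label{stalk} Let $s\in\oS$.
\begin{enumerate}
\item The Hermitian lattice $\cL_s$ has weight $w$. The map $\sigma_s:\cL_{s,\C}\to\cN_s$ is onto, and its kernel is a maximal positive definite subspace.
\item Over a neighborhood of $s$, the set $Z_d$ lies in the graphs of finitely many elements of $\cL_s$. In particular, $Z_d$ is compact.
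\end{enumerate} \end{lemma}

\begin{proof} The limit mixed Hodge structure at $s$ has weight filtration $W_0\subset W_1\subset W_2$, with $W_1=W_0^\perp$ and with $W_2/W_1$ of Hodge type $(1,1)$. The monodromy logarithms $N_i$ kill $W_1$, and their sum maps $W_2/W_1$ isomorphically onto $W_0/R$. Hence $\cL_s$ is the lattice in $W_1$, and its radical is the lattice in $W_0$. The rank of the radical has grown by as much as the rank of the lattice has dropped, so the weight is still $w$. Furthermore, $\oF_s$ surjects onto $W_2/W_1$, and $\oF_s\cap W_1$ maps isomorphically onto the positive part of $W_1/W_0$. This proves (1).

For $v\in\cL_s$, let $\|v\|_s$ be the Hodge norm of its image in $W_1/W_0$. Then $|\langle u,v\rangle|\leq\|u\|_s\|v\|_s$, and $\|v\|_s^2=Q(v)$ when $\sigma_s(v)=0$. If $u$ lies in the radical of $\cL_s$, then $\|u\|_{s'}\to 0$ as $s'\to s$. Indeed, in coordinates $z_i$ for the boundary, the Hodge metric on $W_0/R$ is proportional to the inverse of $-\sum N_i\log|z_i|+O(1)$, where the $N_i$ are viewed as semipositive forms with definite sum. For $s'$ in the boundary, the estimate follows by passing to the limit.

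The pairing takes values in a discrete set. So if $s'$ is close to $s$ and $(s',v)\in Z_d$, then $v$ is orthogonal to a fixed set of generators of the radical of $\cL_s$. That is, $v\in\cL_s$. Finally, $Q$ is positive definite on $\ker\sigma_s$, so the vectors of norm $d$ in $\cL_{s,\C}\cap\ker\sigma_{s'}$ are uniformly bounded for $s'$ near $s$. This proves (2). \end{proof}

\begin{definition} The pullback by $\sigma$ of the Thom class of $\cN$ is a class on the part of $|\cL|$ where $Q=d$, with support in $Z_d$. Summing over the sheets of $|\cL|\to\oS$, which is possible by Lemma \ref{stalk}, we get a class $$[Z_d]\in H^{2n}(\oS;\Q).$$ \end{definition}

In particular, $[Z_0]=c_n(\cN)$. The construction is topological, and commutes with pulling back the data $(\cL,Q,\cN,\sigma)$ along a continuous map.

Now let $\cM$ be Hodge-linear of type $(a,b,t)$. Take the closure of $\cM/\C^*$ in the projectivized Hodge bundle over the moduli space of stable pointed curves, or over a product of such spaces in the disconnected case. After passing to a finite cover and resolving singularities, we have a smooth projective variety $\oS$, a family of stable pointed curves $(X_s,\Sigma_s)$, and a line subbundle $L$ of the Hodge bundle of this family. Over the complement $S$ of a suitable divisor, the nonzero vectors of $L$ map dominantly and generically finitely to the smooth locus of $\cM$. The tangent lattices of $\cM$ form a Hermitian variation $T$ on $S$, because a subvariation of an admissible variation is admissible. We have $L\subset\oF$.

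Let $\cH$ be the sheaf on $\oS$ with stalks $H^1(X_s,\Sigma_s;\cO)$. By the Picard-Lefschetz formula, these stalks are the invariants of the local monodromy. So $\cL_s$ is a primitive mixed Hodge substructure of $\cH_s$. Consider, inside the \'etal\'e space of $\cL_\C$, the set $$Y:=\{(s,v)\in|\cL_\C|\,\big{|}\,0\neq v\in L_s\}.$$ Its points are the pairs $(s,\omega)$ where $\omega\in L_s$ is a nonzero stable differential without residues. Away from the sheet $v=0$, it is the zero set of the section $v\bmod L$ of the bundle $\oT/L$, whose rank is $\dim\oS$. Hence every compact open subset $\Xi\subset Y$ has a localized Euler number $e(\Xi)\in\Z$.

Given $(s,\omega)\in Y$, call an irreducible component of $X_s$ {\it null} if $\omega$ vanishes identically on it. Let $X'$ be the normalization of the union of the other components, and let $\Sigma'\subset X'$ consist of the marked points and the preimages of nodes. Any zero of $\omega$ on $X'$ away from the nodes is a limit of zeroes of nearby differentials, and so is marked. Thus $$\tp(s,\omega):=(X',\omega,\Sigma')$$ is a translation surface. It is the limit in the sense of Mirzakhani and Wright \cite{mw}, and the next two lemmas are close to the description of the boundary in \cite{mw, cw}. Let $X_s^0$ be the union of the null components, the nodes, and the marked points.

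\begin{lemma}\label{top} Every connected component of $X_s^0$ contains a marked point. The natural map $H^1(X',\Sigma';\cO)\to\cH_s$ is a primitive isometric embedding of mixed Hodge structures. In particular, $\omega\in\cL_s$ if and only if $\tp(s,\omega)$ is a tiling. \end{lemma}

\begin{proof} Suppose a connected component of $X_s^0$ has no marked point. A neighborhood of it deforms, in a nearby smooth fiber, to a connected surface $P$ with nonempty boundary. By stability, $P$ is not a disc. The boundary circles surround points of $\Sigma'$, at which $\omega$ has orders $m_i\geq 0$. By the Poincar\'e-Hopf theorem, the nearby differential has $-\chi_{top}(P)+\sum(m_i+1)>0$ zeroes in $P$. These are marked, a contradiction.

The rest follows from the exact sequence of the triple $(X_s,X_s^0,\Sigma_s)$, because $H^1(X_s,X_s^0)=H^1(X',\Sigma')$, the group $H^0(X_s^0,\Sigma_s)$ vanishes, and $H^1(X_s^0,\Sigma_s)$ is torsion-free. \end{proof}

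In \cite{es}, a tiling whose singularities have collided is weighted using its stabilizer. The following function $\nu$ plays the same role here.

\begin{lemma}\label{local} Every fiber of $\tp$ is compact and open in $Y$. Define a function on translation surfaces by $$\nu(X'):=|\Aut(X')|\cdot e(\tp^{-1}(X')).$$ In a period chart around any $X'$, we have $\nu=\sum_j e_j\mathbf{1}_{T_{j,\C}}$ for finitely many integers $e_j$ and primitive sublattices $T_j\subset H^1(X',\Sigma';\cO)$. If $e_j\neq 0$, then each surface of $T_{j,\C}$ near $X'$ is of the form $\tp(s,\omega)$, in such a way that $T_j$ is the preimage of $\cL_s$. \end{lemma}

\begin{proof} Let $H=H^1(X',\Sigma';\cO)$, let $u_0\in H_\C$ be the period class of $X'$, and let $X_u$ be the surface with period class $u$, for $u$ in a small closed ball $\Delta$ around $u_0$. Let $E$ be the \'etal\'e space of the sheaf ${\rm Hom}(H,\cH)$. Define $\Phi_u\subset E$ to be the set of $(s,\phi)$ such that $\phi$ is induced by an isomorphism $X_u\cong\tp(s,\omega)$ for some $\omega\in L_s$. In that case, $\omega=\phi(u)$.

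We first show that $\{(u,s,\phi)\,|\,u\in\Delta,\ (s,\phi)\in\Phi_u\}$ is compact. For a sequence in this set, the curve $X_{s_k}$ is obtained by gluing $X_{u_k}$ to a stable pointed curve $C_k$, the union of the null components. Along a subsequence, $u_k$, $s_k$, and $C_k$ converge to limits $u$, $s$, and $C$. Since the moduli stack of stable curves is separated, the identifications subconverge to one of $X_s$ with $X_u\cup C$. The limit differential lies in $L_s$, vanishes on $C$, and is the given one on $X_u$. The resulting $\phi$ has germ $\phi_k$ at $s_k$ for large $k$.

Next, let $(s_0,\phi)\in\Phi_{u_0}$, and suppose that $(s,u)$ is near $(s_0,u_0)$ with $\omega=\phi(u)\in L_s$. We claim that $(s,\phi)\in\Phi_u$. Let $P\subset X_s$ be the deformation of a small neighborhood of a connected component of $X_{s_0}^0$. The class $\phi(u)$ vanishes on $H_1(P,\Sigma_s\cap P)$. So $\omega=df$ for a holomorphic function $f$ on $P$ which vanishes at the marked points. Lemma \ref{top}, applied to $(s,\omega)$, shows that $f$ also vanishes on all null components, nodes, and zeroes of $\omega$ in $P$.

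As $\omega$ has no periods around the necks, $f$ depends continuously on $(s,u)$. So it is close to $z^{m_i+1}$ near the $i$th boundary circle of $P$. Hence, over a small disc, $f$ is proper and is a covering away from the origin. The non-null components of $P$ are therefore discs, one for each boundary circle, on which $f$ is equivalent to $z^{m_i+1}$. Since $P$ is connected and contains a marked point, the center of each disc is a node or a marked point, and the discs contain no others. Thus $\tp(s,\omega)$ is a small deformation of $X'$ within its stratum, with period class $u$. This proves the claim.

Together, the two statements give a neighborhood $U$ of $\Phi_{u_0}$ in $E$ such that, after shrinking $\Delta$, $$\Phi_u=\{(s,\phi)\in U\,\big{|}\,\phi(u)\in L_s\}\quad\textrm{for all }u\in\Delta.$$ We may assume that $U$ has finitely many components $U_j$, each meeting $\Phi_{u_0}$. The group $\Aut(X_u)$ acts faithfully on $H$. So $(s,\phi)\mapsto(s,\phi(u))$ is a covering of degree $|\Aut(X_u)|$ from $\Phi_u$ onto $\tp^{-1}(X_u)$, and this fiber is compact and open in $Y$. It follows that $\nu(X_u)$ is the Euler number of the section $\phi(u)\bmod L$ along $\Phi_u$.

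The sublattice $T_j:=\phi^{-1}(\cL_s)$ is constant on $U_j$. If $u\notin T_{j,\C}$, then $\Phi_u$ misses $U_j$. For $u\in T_{j,\C}\cap\Delta$, the sections $\phi(u)\bmod L$ of $\oT/L$ on $U_j$ form a continuous family whose zeroes stay in a compact set. Their Euler number $e_j$ is therefore constant. If $e_j\neq0$, each of them has a zero. \end{proof}

\begin{proposition}\label{localize} There are integers $c>0$ and $c_i$, and finitely many Hodge-linear varieties $\cM_i$, such that for all $d\geq 1$, $$\int_{\oS}[Z_d]\cdot c_{a-1}(\oF/L)=c\,n_\cM(d)+\sum_i c_i\,n_{\cM_i}(d).$$ Each $\cM_i$ has smaller dimension than $\cM$ and weight at most $w$. If $\cM$ is defined over $\Q$, so are the $\cM_i$. \end{proposition}

\begin{proof} Split $\oT/L\cong\oF/L\oplus\cN$ smoothly, and scale the first component of the section $v\bmod L$ to zero. On the part of $|\cL|$ where $Q=d$, the zeroes remain in the compact set $Z_d$ during this homotopy. So the lefthand side is $e(Y\cap Z_d)$. By Lemmas \ref{top} and \ref{local}, it equals $\sum\nu(X')/|\Aut(X')|$, summed over all tilings $X'$ of degree $d$. It remains to show that $\nu=c\,m_\cM+\sum c_i\,m_{\cM_i}$.

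As a set, $Y$ is a constructible subset of the total space of $L$. Partition it into finitely many irreducible locally closed pieces $B$, on which the topological type of $X_s$ and of its null part is constant. Then $\tp$ is a morphism from $B$ to a stratum. The preimages of the $\cL_s$ in $H^1(X',\Sigma';\cO)$ form a local system $T_B$ on $B$, whose complex span contains the period class. So the closure $\cM_B$ of $\tp(B)$ has dimension at most ${\rm rank}\,T_B$.

In Lemma \ref{local}, collect the terms with equal $T_j$ and discard those with coefficient zero. The resulting expression is unique, because the indicator functions of distinct subspaces are linearly independent as germs at a common point. Consider one of the remaining $T_j$. By the last assertion of the lemma, a ball in $T_{j,\C}$ is covered by those $\cM_B$ for which ${\rm rank}\,T_B={\rm rank}\,T_j$. Hence it is a branch of one of them.

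By uniqueness, the branches of this $\cM_B$ which occur in $\nu$ with a given nonzero coefficient form an open and closed subset of its normalization. So all of its branches occur, with the same coefficient. Each is the preimage of some $\cL_s$ under an embedding of mixed Hodge structures. Therefore $\cM_B$ is Hodge-linear, and is defined over $\Q$ if $\cM$ is. The ranks of $T_j$ and of its radical are at most those of $\cL_s$ and of its radical. So $\cM_B$ has weight at most $w$, by Lemma \ref{stalk}.

We have written $\nu$ as an integral combination of the functions $m_{\cM_B}$. One piece $B$ is dense in $L$, and for it $\cM_B=\cM$. The others have smaller dimension. Over a general point of $\cM$, the fiber of $\tp$ is finite and nonempty, and consists of transverse zeroes because the periods are coordinates on $\cM$. Hence $c>0$. \end{proof}

\section{Theta Series of Hermitian Variations}

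Let $q=e^{2\pi i\tau}$ and $y={\rm Im}\,\tau$.

\begin{definition} A holomorphic function $G$ on the upper half-plane is {\it quasimodular} of weight $w$ for $\Gamma_0(N)$ if there are finitely many holomorphic functions $G_m$ of moderate growth such that \begin{align}\label{quasi}\chi(D)^{-w}(C\tau+D)^{-w}\,G\left(\frac{A\tau+B}{C\tau+D}\right)=\sum_{m\geq 0} G_m(\tau)\left(\frac{C}{C\tau+D}\right)^m\end{align} for all $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Gamma_0(N)$. \end{definition}

We take $N$ divisible by the conductor of $\chi$. The character disappears when $w$ is even. Equivalently \cite{kz}, the {\it completion} $\sum G_m(\tau)(2iy)^{-m}$ transforms with weight $w$ and character $\chi^w$, and is bounded at the cusps.

We begin with the theta integral, in a setting where it converges absolutely. The integrand is a version of the theta forms of Kudla-Millson \cite{km} and Funke-Millson \cite{fm}. The use of Mathai-Quillen forms to build such integrands goes back to Garc\'ia \cite{garcia}.

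\begin{proposition}\label{integral} Let $T$ be a Hermitian variation of weight $w$. Let $B$ be a closed connected oriented manifold of dimension $2n$, and let $g:B\to\oS$ be a continuous map such that $g^{-1}\cL$ is locally constant. Then $$G(\tau):=\sum_{d\geq0}q^d\int_Bg^*[Z_d]$$ is quasimodular of weight $w$ for some $\Gamma_0(N)$. \end{proposition}

\begin{proof} Pull everything back to $B$. Let $(a,b,t)$ now denote the type of the local system $\cL$ on $B$, and let $R$ be its radical. By Lemma \ref{stalk}, we still have $w=a+b+2t$ and $n=b+t$, and $\cN=\cL_\C/F$ for a bundle $F$ of maximal positive definite subspaces. A homotopy of $F$ does not change $G$, so we may assume that $F$ is smooth.

We first sum over the radical. Let $\Lambda=\cL/R$. Write $v=v^++v^-$ for the decomposition of $v\in\Lambda_\C$ along the image of $F$ and its orthogonal complement $\cN'$. Choose a smooth projection $\rho:\cL_\C\to R_\C$ which kills $F$. Then $\cN\cong\cN'\oplus R_\C$ and $\sigma(v)=(v^-,\rho(v))$. The projection descends to a map from $|\Lambda|$ to the torus bundle $R_\C/R$. The sum of the Thom classes of $R_\C$, taken over all lifts to $\cL$ of a vector of $\Lambda$, is the pullback by this map of the class of the zero section.

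By an argument of Sullivan \cite{sullivan}, the zero section is cohomologous to the flat form which restricts to the unit volume form on each fiber. Indeed, both classes are fixed by pushforward along multiplication by $2$. Their difference lies in the part of the Leray filtration coming from fiber degrees $k<2t$, where this pushforward has eigenvalues $2^{2t-k}\neq 1$. So the difference vanishes. The pullback of the flat form to $|\Lambda|$ is a closed $2t$-form $\alpha(v)$. It is a homogeneous polynomial of degree $2t$ in $(\nabla\rho)(v)$, and hence in $v$.

Give $\cN'$ the metric $-Q$ and a compatible connection. Let $\Omega$ be the Mathai-Quillen Thom form \cite{mq}. It is closed and rapidly decreasing, and its pullback by a section $\xi$ is $e^{-4\pi|\xi|^2}$ times an even polynomial of degree at most $2b$ in $\nabla\xi$. Define a top-degree form on $B$ by \begin{align*}\Theta(\tau)&:=\sum_{v\in\Lambda}(\sqrt{y}\,v^-)^*\Omega\wedge\alpha(v)\,q^{Q(v)}\\ &\phantom{:}=y^{-t}\sum_{v\in\Lambda}P(\sqrt{y}\,v)\,q^{Q(v^+)}\,\overline{q}^{\,-Q(v^-)}.\end{align*} Here $P$ is an even polynomial of degree at most $2n$, with values in forms. So $\Theta$ is a Siegel theta function with a polynomial insertion.

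Now integrate over $B$ and collect the vectors by their norm. Let $|\Lambda|_d\to B$ be the covering space formed by the vectors of norm $d$. Then $$\int_B\Theta(\tau)=\sum_{d\in\Z}q^d\int_{|\Lambda|_d}(\sqrt{y}\,v^-)^*\Omega\wedge\alpha(v).$$ On $|\Lambda|_d$ we have $Q(v^+)-Q(v^-)=d+2|v^-|^2$. Thus $|v^-|$ is proper, and the volume of $|\Lambda|_d$, the derivative of $v^-$, and the form $\alpha$ grow polynomially in $|v^-|$. The form $\Omega$ differs from a compactly supported Thom form by the differential of a rapidly decreasing form. By Stokes' theorem, the $d$th integral is therefore $\int_Bg^*[Z_d]$. It vanishes when $d<0$, since $v^-$ then has no zeroes. Hence $\int_B\Theta(\tau)=G(\tau)$.

Let $N$ be a multiple of the level of $\Lambda$, regarded as an even $\Z$-lattice with the form $2Q$. Let $\Delta$ be the Laplacian of the majorant of this form. If $P_0$ is homogeneous of degrees $m^+$ in $v^+$ and $m^-$ in $v^-$, then by Theorem 4.1 of \cite{borcherds}, $$\sum_{v\in\Lambda}(e^{-\Delta/8\pi y}P_0)(v)\,q^{Q(v^+)}\,\overline{q}^{\,-Q(v^-)}$$ transforms under $\Gamma_0(N)$ with weight $(a+m^+,b+m^-)$ and character $\chi^{a+b}=\chi^w$. Multiplied by $y^{b+m^-}$, it has weight $(a-b+m^+-m^-,0)$. Write $P$ as a sum of polynomials $e^{-\Delta/8\pi}P_0$, for which $m^++m^-$ is even and at most $2n$. Grouping them by the integer $k=n-(m^+-m^-)/2\geq 0$, and integrating over $B$, we find $$G(\tau)=\sum_{k\geq 0} y^{-k}f_k(\tau).$$ The $f_k$ are smooth functions of moderate growth which transform with weight $(w-2k,0)$ and character $\chi^w$.

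It follows that the lefthand side of (\ref{quasi}) equals $$\sum_k f_k(\tau)\left(\frac{1}{y}-\frac{2iC}{C\tau+D}\right)^k.$$ This is a polynomial in $C/(C\tau+D)$ whose coefficients $G_m$ have moderate growth and do not depend on the matrix. Its value is holomorphic for every matrix in $\Gamma_0(N)$. Inverting a Vandermonde matrix shows that the $G_m$ are holomorphic. \end{proof}

Cycles as in Proposition \ref{integral} need not span the homology of $\oS$. On a compactified modular curve, they are all null-homologous. But they do span on a large enough Shimura variety.

Let $\Lambda$ be a nondegenerate Hermitian lattice of signature $(p,n)$. Let $\cX$ be the quotient of the space of positive $p$-planes in $\Lambda_\C$ by a neat subgroup of finite index in $U(\Lambda)$. Let $\oX$ be a smooth projective toroidal compactification with simple normal crossings boundary, and let $\pi:\oX\to\cX^*$ be the map to the Baily-Borel compactification. The lattice $\Lambda$ defines a Hermitian variation on $\cX$. We use the following facts from \cite{amrt, pink}.

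\begin{enumerate}
\item[(i)] The strata $\cX_W$ of $\cX^*$ are indexed by the finitely many orbits of primitive isotropic sublattices $W\subset\Lambda$, including $W=0$. If $W$ has rank $t$, then $\cX_W$ is smooth of dimension $(p-t)(n-t)$. Its closure is the union of the $\cX_{W'}$ with $W'\supset W$.
\item[(ii)] The preimage $D_W:=\pi^{-1}(\cX_W)$ is a topological fiber bundle over $\cX_W$. Along $D_W$, the sheaf $\cL$ is locally constant with stalk $W^\perp$.
\item[(iii)] Each toroidal stratum in $D_W$ is a torus bundle over the mixed Shimura variety $A_W$ which classifies the mixed Hodge structures on $W^\perp$ as in Definition \ref{variation}, with level structure. The projection sends $s$ to the structure on $\cL_s$.
\end{enumerate}

For ball quotients, Greer and Tayou \cite{gt} split homology classes into an interior part and a boundary part, and treat the two separately. The next proposition is such a splitting in any signature.

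\begin{proposition}\label{span} If $p\geq 3n$, then $H_{2n}(\oX;\Q)$ is spanned by the images of the groups $H_{2n}(D_W;\Q)$. Hence Theorem \ref{modularity} holds for $\oX$. \end{proposition}

\begin{proof} By (ii), the cohomology sheaves of $R\pi_*\Q$ are locally constant on each $\cX_W$. So the decomposition theorem \cite{bbd} gives $$R\pi_*\Q\cong\bigoplus_{W}\bigoplus_{k\geq0}IC(V_{W,k})[-k].$$ Here $V_{W,k}$ is a local system on $\cX_W$, and $IC(V_{W,k})$ is its intersection complex on the closure of $\cX_W$, normalized to equal $V_{W,k}$ in degree zero over $\cX_W$.

Suppose $x\in H^{2n}(\oX;\Q)$ restricts to zero on every $D_W$. Write $x=\sum x_{W,k}$ with $x_{W,k}\in H^{2n-k}(\cX^*,IC(V_{W,k}))$. By proper base change, the restriction of $x_{W,k}$ to $H^{2n-k}(\cX_W,V_{W,k})$ is one component of $x|_{D_W}$, and so vanishes.

By (i), the complement of $\cX_W$ in its closure is either empty or has complex codimension at least $$p+n-2t-1\geq p-n+1>2n.$$ The intersection complex agrees with the derived pushforward from $\cX_W$ in degrees below this codimension. So restriction to $\cX_W$ is injective in degrees at most $2n$, and $x=0$. The first statement follows by duality.

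By a theorem of Thom, $H_{2n}(D_W;\Q)$ is spanned by images of closed oriented manifolds. By (ii), Proposition \ref{integral} applies to each of them. \end{proof}

We reduce to this case by the embedding trick of Borcherds \cite{borcherds}. Let $\Lambda_0$ be a positive definite Hermitian lattice. Declaring $\Lambda_{0,\C}$ to have Hodge type $(1,0)$ makes $T\oplus\Lambda_0$ a Hermitian variation, with the same bundle $\cN$ as $T$. Its generating series is that of $T$ multiplied by the theta series of $\Lambda_0$.

\begin{lemma}\label{pullback} Theorem \ref{modularity} holds for $T\oplus\Lambda_0$ whenever ${\rm rank}\,\Lambda_0\geq 3n$. \end{lemma}

\begin{proof} Split the radical $R$ off a fiber of $T\oplus\Lambda_0$, and adjoin an isotropic lattice dual to $R$. This gives a nondegenerate lattice $\Lambda$ of signature $(p,n)$ with $p\geq3n$, in which $R^\perp$ is the fiber of $T\oplus\Lambda_0$.

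After a finite cover of $S$, the variation defines a period map $S\to A_R$. This map is algebraic. Indeed, its projection to the pure Shimura variety is algebraic by Borel's theorem \cite{borel}, and the lift to $A_R$ is given by admissible sections of an abelian scheme, which are algebraic \cite{saito}. Choose a multisection of the pullback to $S$ of a torus bundle in (iii), then compactify and resolve. We obtain a smooth projective variety $\oS'$, a generically finite surjection $\oS'\to\oS$, and a morphism $f:\oS'\to\oX$. Off a normal crossings divisor, the two pullbacks of $(\cL,Q,\cN,\sigma)$ to $\oS'$ agree.

We claim that they agree everywhere. Suppose $f(s)\in D_W$ with $W\supset R$. Then $W/R$ is the cusp which the pure variation $R^\perp/R$ approaches at $s$. So $W^\perp$ is the term $W_1$ of the limit weight filtration on $T\oplus\Lambda_0$. By the proof of Lemma \ref{stalk}, the two sheaves $\cL$ agree. By Lemma \ref{stalk}(1), both bundles $\cN$ are generated by $\sigma(\cL)$, so they agree too.

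Thus the two pullbacks of $[Z_d]$ coincide. Since $H^*(\oS;\Q)$ injects into $H^*(\oS';\Q)$, the lemma follows from Proposition \ref{span}. \end{proof}

\begin{proof}[Proof of Theorem \ref{modularity}] Let $G\in\Q[[q]]$ be the pairing of $\sum[Z_d]q^d$ with a rational homology class. Let $\theta(\tau)=\sum_{z\in\cO}q^{|z|^2}$, which is modular of weight one and character $\chi$. Apply Lemma \ref{pullback} to $\Lambda_0=\cO^{3n}$, with the standard form scaled by an integer $k\geq1$. We find that $G(\tau)\,\theta(k\tau)^{3n}$ is quasimodular of weight $w+3n$ for some $\Gamma_0(N_k)$.

Taking $k=1$ shows that $G$ is meromorphic on the upper half-plane, and satisfies (\ref{quasi}) for $\Gamma_0(N_1)$ with meromorphic $G_m$. For every $k$, the completion of $G(\tau)\,\theta(k\tau)^{3n}$ is then the completion of $G$ times $\theta(k\tau)^{3n}$. At a given point $\tau$, we have $\theta(k\tau)\neq0$ for large $k$. At a given cusp $x\in\Q$, the form $\theta(k\tau)$ is nonzero when $kx\in\Z$, since $\theta$ is nonzero at the cusp $0$. So the $G_m$ are holomorphic, and the completion of $G$ is bounded at the cusps. \end{proof}

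\section{Generating Functions for Numbers of Tilings}

We now combine the results of the previous two sections. By Proposition \ref{hodge}, Theorem \ref{intro} is a special case of the following.

\begin{theorem}\label{general} Let $\cM$ be Hodge-linear of weight $w$. Then $h_\cM(q)$ is a sum of quasimodular forms of weights at most $w$ for some $\Gamma_0(N)$. If $\cM$ is defined over $\Q$, only even weights occur. \end{theorem}

\begin{proof} By Theorem \ref{modularity}, the series $$G(\tau):=\sum_{d\geq 0}q^d\int_{\oS}[Z_d]\cdot c_{a-1}(\oF/L)$$ is quasimodular of weight $w$. By Proposition \ref{localize}, \begin{align}\label{recursion} c\,h_\cM=G-G(i\infty)-\sum_ic_i\,h_{\cM_i}\end{align} with $c>0$. The $\cM_i$ have smaller dimension and weight at most $w$, so the first statement follows by induction on dimension. If $\cM$ is defined over $\Q$, then $a=b$ and $w$ is even. The $\cM_i$ are again defined over $\Q$, which gives the second statement. \end{proof}

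\begin{remark}\label{plain} The theorem also holds if each tiling in $\cM$ is counted without the factor $m_\cM(X)$. The intersections of branches of $\cM$ sweep out finitely many Hodge-linear varieties of no greater weight, namely the images of the components of the fiber powers of its normalization. By inclusion-exclusion, the indicator function of $\cM$ is an integral combination of their functions $m_{\cM'}$. \end{remark}

\begin{example} We check Theorem \ref{modularity}, including its constant term, for tori with one marked point. Take $\oS$ to be a finite cover of the moduli stack of stable elliptic curves, and divide all degrees by the degree of the cover. The bundle $\cN$ is dual to the Hodge bundle, so $[Z_0]$ has degree $-\frac{1}{24}$. For $d\geq 1$, the points of $Z_d$ are the sublattices of index $d$ in $\Z[i]$. The series is $$-\frac{1}{24}+\sum_{d\geq1}\sigma_1(d)q^d,$$ the Eisenstein series of weight $2$, where $\sigma_1(d)$ is the sum of the divisors of $d$.

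More generally, the orbit of a connected surface with $m$ squares whose periods generate $\Z[i]$ is closed. Its count $n_\cM(d)$ is proportional to $\sigma_1(d/m)$, which we take to be zero unless $m$ divides $d$. So the level $N$ is unbounded, even within a single stratum. \end{example}

We end with the application to volumes. Normalize the Lebesgue measure on each branch $T_\C$ so that $T$ has covolume one. The {\it Masur-Veech volume} $\Vol(\cM)$ is the measure of the set of surfaces in $\cM$ of area at most one.

\begin{corollary} If $\cM$ is an arithmetic orbit closure of rank $r$, then $\Vol(\cM)$ is a rational multiple of $\pi^{2r}$. \end{corollary}

\begin{proof} We first bound the terms of (\ref{recursion}). Each $\cM_i$ is defined over $\Q$, so its tilings, like those of $\cM$, form a union of $SL_2(\Z)$-orbits. Fix a stratum of connected surfaces and $\eta>0$. By the nondivergence theorem of Minsky and Weiss \cite{minsky}, some compact set of area one surfaces has measure at least $1-\eta$ for every $SL_2(\R)$-invariant probability measure. Apply this to closed orbits. After we enlarge the compact set, it contains up to scale all but a proportion $2\eta$ of any $SL_2(\Z)$-orbit of square-tiled surfaces.

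The surfaces all of whose components lie, up to scale, in given compact sets are covered by finitely many conical period charts. On each chart, the area is comparable to the square of a norm, and the algebraic varieties $\cM$ and $\cM_i$ consist of finitely many linear pieces. Let $\delta=\dim\cM$. Counting lattice points in these pieces and letting $\eta\to0$ gives $$\sum_{d\leq D}n_\cM(d)\sim\Vol(\cM)D^\delta\qquad\textrm{and}\qquad\sum_{d\leq D}n_{\cM_i}(d)=O(D^{\delta-1}).$$ Set $q=e^{-x}$. By (\ref{recursion}), we have $G\sim c\,\delta!\Vol(\cM)\,x^{-\delta}$ as $x\to 0$.

On the other hand, $G$ has rational coefficients and even weight $w=2\delta-2r$. So $G=\sum_k(q\partial_q)^kf_k$, where $f_k$ is a modular form of weight $w-2k$ for $\Gamma_0(N)$ with rational coefficients. In weight $2$, we also allow the Eisenstein series of the example. The constant term of $f_k$ at the cusp $0$ is rational, because the Fricke involution preserves rationality of coefficients. Hence $$G=\sum_{k=0}^{w/2}\gamma_k\,\pi^{w-2k}x^{k-w}+o(1)\qquad\textrm{with }\gamma_k\in\Q.$$ The term in $x^{-\delta}$ has $k=\delta-2r$, and then $w-2k=2r$. \end{proof}

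For the gothic locus, which has rank two, this agrees with the computation of Torres-Teigell \cite{torres}, who found the volume to be a rational multiple of $\pi^4$.

\end{document}
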